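# The stable homotopy groups of spheres have large rank in almost every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $B$, the $p$-rank of the $n$-th stable stem is at least $(\log n)^B$ for a set of $n$ of density one. At $p=2$ the same holds for the kernel of the tmf-Hurewicz map, modulo the image of $J$. Consequently very exotic spheres exist in almost all dimensions. The main step is a periodicity theorem with linear bounds, valid at all primes and heights.

## 1. Introduction

### Previous results

Bhattacharya, Bobkova and Quigley [BBQ] proved that for seven residues $m$ and all $k\ge0$, the group $\pi_{m+192k}\mathbb S$ contains an element of order 2 with trivial image in $\pi_*\mathrm{tmf}$. Bobkova and Quigley [BQ] added further residues. The strongest result of this kind known to me is that of Carrick and Davies [CD]. They construct 125 such families, in the nineteen residues
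$$23,\ 26,\ 47,\ 48,\ 71\text{–}74,\ 95,\ 119,\ 120,\ 122,\ 143\text{–}145,\ 167\text{–}170 \pmod{192}.$$
Together with [BHHM, BMQ], these papers give very exotic spheres (those bounding no parallelizable manifold) in a little over half of the residue classes modulo 192. Hou, Kong and Xu [HKX] recently proved a density-one theorem for exotic complex projective spaces.

Burklund [Bu1] surveyed the known lower bounds on ranks. They were a constant for the average rank, and $\log\log n$ for the maximum rank, the latter from Oka's divided $\beta$-elements. He asked for a family of unbounded average size. Unboundedness of the average rank has since been announced as a consequence of the disproof of the telescope conjecture [BHLS]. As I recall it, the announced bound has order $\log\log n$.

Further survival results for divided $\beta$-elements at $p\ge5$ appear in [Lin, HW]. They are not used here.

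### New results

Write $\operatorname{rk}$ for the minimal number of generators of a $\mathbb Z_{(p)}$-module. Let $\kappa(n)$ be the largest $r$ such that $\pi_n\mathbb S$ contains a subgroup $(\mathbb Z/2)^r$ that maps to zero in $\pi_n\mathrm{tmf}$ and injects into $\operatorname{coker}J$.

**Theorem A.** Fix a prime $p$ and an integer $B\ge0$.

1. For all but $O(X/\log X)$ integers $1\le n\le X$, we have $\operatorname{rk}\pi_n\mathbb S_{(p)}\ge(\log X)^B$.
2. For all but $O(X/\log X)$ integers $1\le n\le X$, we have $\kappa(n)\ge(\log X)^B$. In particular, for **every** residue $m$ modulo 192, $\kappa(m+192k)\ge(\log k)^B$ for a set of $k$ of density one.
3. For every $r$ and $\varepsilon>0$ there is a finite union of residue classes, contained in $6+8\mathbb Z$ and of relative density greater than $1-\varepsilon$ in it, such that $\kappa(n)\ge r$ for every positive $n$ in this union.

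Part 3 gives complete arithmetic progressions inside 24 residue classes modulo 192, none of which is among the nineteen above.

**Corollary.** Very exotic spheres exist in all but $O(X/\log X)$ dimensions $n\le X$. Outside a set of that size, $\Theta_n/bP_{n+1}$ has $p$-rank at least $(\log X)^B$.

Theorem A rests on two further theorems. Write $\langle j\rangle$ for the least power of $p$ that is at least $j$.

**Theorem B (linear periodicity).** For each prime $p$ and each $h\ge1$ there are positive integers $e,C$ with the following property. Let $j_0=1$, and let $j_1,\dots,j_h$ be positive integers such that $C\langle j_{i-1}\rangle$ divides $j_i$ for each $i$. Then there are cofibre sequences
$$\Sigma^{j_i|v_i|}V_i\xrightarrow{f_i}V_i\to V_{i+1}\qquad(1\le i\le h),\qquad V_1=\mathbb S/p^e,$$
in which $f_i$ induces multiplication by $v_i^{j_i}$ on $BP_*V_i=BP_*/(p^e,v_1^{j_1},\dots,v_{i-1}^{j_{i-1}})$.

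The periodicity theorem of Hopkins and Smith [HS] gives such spectra, but with no bound on $j_i$ in terms of $j_{i-1}$.

**Theorem C.** Let $E_r^{s,t}$ be the $p$-local Adams–Novikov spectral sequence of the sphere, and let $h\ge2$. There is $c>0$ such that
$$\operatorname{rk}E_\infty^{h,t}\ge c(\log T)^{h-1}$$
for all but $O(T/\log T)$ of the positive multiples $t\le T$ of $8(p-1)$. Also
$$\sum_{t\le T}\operatorname{rk}E_2^{h,t}=O\big(T(\log T)^{h-1}\big).$$
Thus the $h$-line has average rank of order exactly $(\log T)^{h-1}$ on every page.

Theorem A allows an exceptional set, so it does not contain the "for every $k$" statements of [BBQ, CD]. I do not compute the constants, and I make no claim about $K(2)$-localization.

### Method

Section 2 proves a homotopical form of the congruence $(x+\tau y)^{ar}\equiv x^{ar}\pmod{(a,\tau^r)}$, for $a$ and $r$ powers of $p$. It uses James–Hopf maps, in a way suggested by the proof of the nilpotence theorem [DHS].

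Sections 3 and 4 apply this to the Adams filtration based on one fixed generalized Moore spectrum. The multiplicative structures, and the idea of filtering by such a quotient, come from Burklund [Bu2].

Theorem B makes many Greek letter elements [MRW] permanent cycles. Sections 5 and 6 show by counting that almost all of them are nonzero and independent at $E_\infty$.

Spectra are $p$-local until Section 7. Implied constants may depend on $p$, $h$, $B$ and cohomological degree.

## 2. Lifting powers in filtered rings

A filtered spectrum is a diagram $Y=(\cdots\to Y^{w+1}\to Y^w\to\cdots)$. Filtered spectra are symmetric monoidal under Day convolution, with unit $\mathbb 1$. Put $\pi_{n,s}Y=\pi_nY^{n+s}$, and let $\Sigma^{n,s}$ denote the corresponding shift. Ordinary suspension is $\Sigma^{1,-1}$.

The structure maps give $\tau:\Sigma^{0,-1}Y\to Y$. We have $(Y/\tau^r)^w=Y^w/Y^{w+r}$, and an exact sequence
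$$\pi_{n,s+r}Y\to\pi_{n,s}Y\to\pi_{n,s}(Y/\tau^r)\to\pi_{n-1,s+r+1}Y.\tag{1}$$
The realization $\operatorname{Re}Y=\operatorname{colim}_wY^w$ is a symmetric monoidal functor. We call $Y$ complete if $\lim_wY^w=0$.

**Theorem 2.1.** Let $R$ be a filtered $\mathbb E_2$-ring and let $x\in\pi_{2d,s}(R/\tau)$, with $d\ge2$. Let $a>1$ and $r\ge 1$ be powers of $p$, and let $N$ be a positive multiple of $ar$.

1. The class $x^N\otimes1\in\pi_{2dN,sN}(R/\tau\otimes\mathbb S/a)$ lifts to some $z\in\pi_{2dN,sN}(R/\tau^r\otimes\mathbb S/a)$.
2. Suppose $f:R\to R'$ is a map of filtered $\mathbb E_2$-rings and $\hat x\in\pi_{2d,s}R'$ lifts $f(x)$. Then $z$ can be chosen so that $f(z)$ is the reduction of $\hat x^N\otimes1$.

The proof uses a lemma about the James construction $\Omega=J(S^{2d})\simeq\Omega S^{2d+1}$. Its $n$-th stage $J_n$ has one cell in each of the dimensions $0,2d,\dots,2dn$. Its cohomology is a divided power algebra with basis $\gamma_n\in H^{2dn}\Omega$.

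Let $F_n$ be the restriction to $J_n$ of the path fibration over $\Omega$. Thus $F_n$ is the homotopy fibre of $J_n\to\Omega$. The top cell of $J_n$ determines a generator
$$\alpha_n\in\pi_{2dn}(\Omega,J_{n-1})=\pi_{2dn-1}F_{n-1}\cong\mathbb Z.$$

**Lemma 2.2.** Let $N=br$, where $r$ is a power of $p$ and $b\ge2$. The image of $\alpha_N$ in the $p$-local stable homotopy of $F_{N-1}/F_{N-r-1}$ is divisible by $b$.

*Proof.* First let $r=1$, and put $\mathcal G=\Omega^2S^{2d+1}$. Then $F_{b-1}/F_{b-2}\simeq S^{2d(b-1)}\wedge\mathcal G_+$. Since $\mathcal G$ is $(2d-2)$-connected, the group in question is
$$\pi^s_{2d-1}(\mathcal G_+)=\pi_{2d-1}\mathbb S\oplus H_{2d-1}\mathcal G.$$

The first component of $\alpha_b$ is the stable attaching map of $J_b/J_{b-2}$. It vanishes by the James splitting.

The second component is the first differential in the Serre spectral sequence of the path fibration, applied to the generator of $H_{2db}\Omega$. It is $\pm b$ times a generator, because $\gamma_{b-1}\gamma_1=b\gamma_b$. This proves the case $r=1$, for every $d\geq 2$.

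For general $r$, use primes to denote the same constructions on $S^{2dr}$. Let $H:\Omega\to\Omega'$ be a cellular approximation of the $r$-th James–Hopf map. Then $H^*\gamma_1'=\gamma_r$, so
$$H^*\gamma'_m=\frac{\gamma_r^m}{m!}=\Big(\prod_{k=1}^m\binom{kr-1}{r-1}\Big)\gamma_{mr}.$$
The coefficient is $1$ modulo $p$ by Lucas's theorem. By the same theorem, $\gamma_i\gamma_{mr}\equiv\gamma_{mr+i}$ modulo $p$ for $i<r$.

Take coefficients in $\mathbb F_p$. We have shown that $H^*\Omega$ is free over $H^*\Omega'$ on $\gamma_0,\dots,\gamma_{r-1}$. For each $k\ge1$, the map $H$ carries $J_{kr-1}$ into $J'_{k-1}$, and
$$H^*J_{kr-1}=H^*\Omega\otimes_{H^*\Omega'}H^*J'_{k-1}.$$
By change of rings, the map
$$\operatorname{Tor}^{H^*\Omega'}(H^*J'_{k-1},\mathbb F_p)\to\operatorname{Tor}^{H^*\Omega}(H^*J_{kr-1},\mathbb F_p)$$
is an isomorphism. The Eilenberg–Moore spectral sequence then shows that $F_{kr-1}\to F'_{k-1}$ is an isomorphism on mod $p$ cohomology. Both spaces are simply connected and of finite type, so this map is a $p$-local equivalence.

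Taking $k=b$ and $k=b-1$ gives a $p$-local equivalence of pairs
$$(F_{N-1},F_{N-r-1})\to(F'_{b-1},F'_{b-2}).$$
It sends the generator $\alpha_N$ to a unit multiple of the generator $\alpha_b'$. Now apply the case $r=1$ to $\Omega'$. ∎

*Proof of Theorem 2.1.* (1) Filtered spectra are equivalent, symmetric monoidally, to graded modules over $\mathbb S[\tau]=\Sigma^\infty_+\mathbb N$ [Lur, §3]. So $A=\bigoplus_wR^w$ is an $\mathbb E_2$-algebra over $\mathbb S[\tau]$, and $x\in\pi_{2d}(A/\tau)$. It suffices to lift $x^N\otimes1$ to $A/\tau^r\otimes\mathbb S/a$, since we can then take the homogeneous component.

In left $A$-modules, let $\mathrm{Th}_1$ be the pullback of $A\to A/\tau\xleftarrow{x}\Sigma^{2d}A$. This gives a map of cofibre sequences
$$\begin{array}{ccccc}A&\to&\mathrm{Th}_1&\to&\Sigma^{2d}A\\ \|&&\downarrow&&\downarrow{\scriptstyle x}\\ A&\xrightarrow{\tau}&A&\to&A/\tau.\end{array}\tag{2}$$
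The attaching map of $\mathrm{Th}_1$ lies in $\pi_{2d-1}A=\pi_{2d}BGL_1A$. Hence $\mathrm{Th}_1$ is the Thom spectrum of a map $S^{2d}\to BGL_1A$.

Since $A$ is an $\mathbb E_2$-ring, this map extends to an $\mathbb E_1$-map $\Omega\to BGL_1A$. Let
$$\mathrm{Th}_n=A\otimes_{\Sigma^\infty_+\mathcal G}\Sigma^\infty_+F_n$$
be the Thom spectrum of its restriction to $J_n$. The Thom spectrum functor is monoidal [ABG], so $\mathrm{Th}_\bullet$ is an $\mathbb E_1$-algebra in $\operatorname{Fun}(\mathbb N,\mathrm{LMod}_A)$.

This algebra is free on the pointed object $(A\to\mathrm{Th}_1=\mathrm{Th}_1=\cdots)$. Indeed, one can check this on associated graded objects. There both sides are the tensor algebra on $\Sigma^{2d}A$, because $(S^{2d})^n\to J_n$ has degree one on the top cell.

The sequence $A_\bullet=(A\xrightarrow{\tau}A\xrightarrow{\tau}\cdots)$ is also an $\mathbb E_1$-algebra in this category. It is the base change of $n\mapsto\Sigma^\infty_+\{\tau^k:k\ge-n\}$. By freeness, (2) extends to an algebra map $\mathrm{Th}_\bullet\to A_\bullet$. By multiplicativity, the induced map
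$$\Sigma^{2dN}A=\mathrm{Th}_N/\mathrm{Th}_{N-1}\to A_N/A_{N-1}=A/\tau$$
sends the generator $u$ to $x^N$.

The boundary of $u$ in $\pi_{2dN-1}(\mathrm{Th}_{N-1}/\mathrm{Th}_{N-r-1})$ is, up to a unit, the image of $\alpha_N$. By Lemma 2.2 it is divisible by $N/r$, and hence by $a$. So $u\otimes1$ lifts to $(\mathrm{Th}_N/\mathrm{Th}_{N-r-1})\otimes\mathbb S/a$. The image of this lift in $A/\tau^{r+1}\otimes\mathbb S/a$ lifts $x^N\otimes1$. Reduce it modulo $\tau^r$.

(2) The functor $Y\mapsto\pi_{2d,s}(Y/\tau)$ is corepresented by
$$Z=\operatorname{fib}(\tau:\Sigma^{2d,s}\mathbb 1\to\Sigma^{2d,s+1}\mathbb 1).$$
Apply part 1 to the tautological class of the free $\mathbb E_2$-algebra $\mathrm{Free}(Z)=\bigoplus_k\mathrm{Free}_k(Z)$, and project the lift to the summand $k=N$. Let $z$ be its image under the map $\mathrm{Free}(Z)\to R$ defined by $x$.

The composite $\mathrm{Free}(Z)\to R'$ factors through the map $\mathrm{Free}(\Sigma^{2d,s}\mathbb 1)\to R'$ defined by $\hat x$. The filtered spectrum $\mathrm{Free}_N(\Sigma^{2d,s}\mathbb 1)$ vanishes in weights greater than $N(2d+s)$. In weight $N(2d+s)$, therefore, reduction from modulo $\tau^r$ to modulo $\tau$ is an equivalence. So the image of our lift there is the $N$-th power of the generator, tensored with $1$. This proves part 2. ∎

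## 3. A filtered sphere with vanishing lines

Fix $h\ge1$ and put $v_0=p$. For an $\mathbb E_1$-ring $E$, write $E^\bullet$ for the cosimplicial spectrum $E^{\otimes(\bullet+1)}$. We use two known results.

* **Quotients** [Bu2, Theorem 1.4 and its footnote]. If $E$ is an $\mathbb E_{m+1}$-ring with $m\ge2$, and $v\in\pi_*E$ has even degree, then $E/v^{2k}$ admits an $\mathbb E_m$-$E$-algebra structure for every $k>m$.
* **Periodicity** [HS, Theorem 9 and §3]. Every finite $K(i-1)$-acyclic spectrum has a $v_i$-self-map. A map between two such spectra commutes with suitable iterates of any given $v_i$-self-maps.

For $i\geq 1$, some iterate of a $v_i$-self-map $f$ of $V$ induces multiplication by a power of $v_i$ on $BP_*V$. To recall why, first iterate so that $K(i)_*f=v_i^k$. Then $f-v_i^k$ is nilpotent in $BP_*\operatorname{End}(V)$, by the nilpotence theorem [HS, Theorem 3]. Since $v_i$ is central and $p$ is nilpotent in this ring, large $p$-power powers of $f$ and $v_i^k$ agree.

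**Lemma 3.1.** There are maps of $\mathbb E_5$-rings $\mathbb S=M_0\to M_1\to\cdots\to M_{h+1}$, positive integers $e_i$, and classes $x_i\in\pi_{d_i}M_i$ with $d_i=e_i|v_i|$, for $0\le i\le h$, such that:

1. $M_{i+1}=M_i/x_i$ as an $M_i$-module, and $x_0=p^{e_0}$;
2. $x_i$ lifts to a class $\tilde x_i\in\pi_{d_i}\operatorname{Tot}_2M_i^\bullet$ whose $BP$-Hurewicz image is $v_i^{e_i}\cdot1$;
3. $4\le d_1<d_2<\cdots<d_h$.

*Proof.* We construct $M_i$ as an $\mathbb E_{h+6-i}$-ring. For $i=0$, take $e_0$ large and even and apply the quotient theorem.

Suppose $i\ge1$ and $M_i$ has been constructed. It is finite of type $i$. Evaluating a suitable $v_i$-self-map on the unit gives $x\in\pi_*M_i$ whose $BP$-Hurewicz image is a power of $v_i$. Multiplication by $x$ is again a $v_i$-self-map, as one sees from its $K(m)$-Hurewicz images.

The spectrum $\operatorname{Tot}_2M_i^\bullet$ is finite and $K(i-1)$-acyclic. Choose a $v_i$-self-map $f$ of it that induces a power of $v_i$ on $BP$-homology. Suitable iterates of $f$ and $x$ commute with the projection $\operatorname{Tot}_2M_i^\bullet\to M_i$. Evaluating on the unit shows that some power of $x$, and every power of that power, satisfies condition 2. Let $x_i$ be a sufficiently large even such power, and apply the quotient theorem. ∎

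Put $M=M_{h+1}$. Then $M^\bullet$ is a cosimplicial $\mathbb E_4$-ring. So is $BP\otimes M^\bullet$, since $BP$ is an $\mathbb E_4$-ring [BM]. Taking connective covers levelwise, define filtered $\mathbb E_4$-rings
$$\mathcal S^w=\operatorname{Tot}\big((M^\bullet)_{\ge w}\big),\qquad\mathcal B^w=\operatorname{Tot}\big((BP\otimes M^\bullet)_{\ge w}\big).$$
Both are complete, and there is a ring map $\mathcal S\to\mathcal B$. Since $M$ is connective with $\pi_0M=\mathbb Z/p^{e_0}$, their realizations are the $p$-completions of $\mathbb S$ and $BP$ [Bou, Theorem 6.6].

Put $G=\mathcal S/\tau$, so that $\pi_{n,s}G=H^s(\pi_{n+s}M^\bullet)$.

**Lemma 3.2.** There are classes $\xi_i\in\pi_{d_i,1}G$, for $0\le i\le h$, with the following properties.

1. The image of $\xi_i$ in $\mathcal B/\tau$ lifts to a class $\eta_i\in\pi_{d_i,1}\mathcal B$ that realizes to $v_i^{e_i}$. Also $\xi_0$ lifts to $\hat\xi_0\in\pi_{0,1}\mathcal S$ with $\tau\hat\xi_0=p^{e_0}$.
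2. Each $\xi_i$ is represented by a cocycle $\theta_i\in\pi_{d_i+1}(M\otimes M)$, and the square-free monomials in $\theta_0,\dots,\theta_h$ form a basis of $\pi_*(M\otimes M)$ as a left $\pi_*M$-module.

*Proof.* Write $d=d_i$. For a cosimplicial spectrum $Y^\bullet$, put $\Pi(Y^\bullet)=\pi_d\operatorname{Tot}(Y^\bullet_{\le d+1})$. There is a natural exact sequence
$$0\to H^1(\pi_{d+1}Y^\bullet)\to\Pi(Y^\bullet)\to\pi_dY^0.\tag{3}$$
One may replace $\operatorname{Tot}$ by $\operatorname{Tot}_2$ in the definition of $\Pi$, because the fibre of the comparison map has homotopy only in degrees at most $d-2$.

So $\tilde x_i$ gives an element of $\Pi(M^\bullet)$. Its image in $\pi_dM$ is zero. Define $\xi_i$ to be its preimage in (3).

(1) The class $v_i^{e_i}\in\pi_d\operatorname{Re}\mathcal B$ vanishes in $\pi_d(BP\otimes M)$. This group contains $\pi_d(\operatorname{Re}\mathcal B/\mathcal B^{d+1})$, so the class lifts to some $\eta_i\in\pi_d\mathcal B^{d+1}$. By Lemma 3.1(2), $\eta_i$ and $\xi_i$ have the same image in $\Pi(BP\otimes M^\bullet)$. By (3), they agree in $\mathcal B/\tau$. The same argument with $\mathcal S$ in place of $\mathcal B$ gives $\hat\xi_0$.

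(2) The class $\tilde x_i$ provides a homotopy $x_i\otimes1\simeq1\otimes x_i$ in $M_i\otimes M_i$. Combine it with the defining nullhomotopy of $x_i$ in $M_{i+1}$, used once in each factor, to get a loop
$$0\simeq x_i\otimes1\simeq1\otimes x_i\simeq0.$$
This is a class $\theta_i\in\pi_{d+1}(M_{i+1}\otimes M_{i+1})$. It is the image of a lift of $\tilde x_i$ to the fibre of $\operatorname{Tot}_2\to\operatorname{Tot}_0$. So it is a cocycle, and with a suitable orientation its image in $M\otimes M$ represents $\xi_i$.

Let $\partial:M_{i+1}\to\Sigma^{d+1}M_i$ be the quotient map. The first two segments of the loop lie in $M_{i+1}\otimes M_i$. The third is the defining cell of $M_{i+1}$ in the second factor. Hence $(1\otimes\partial)\theta_i=\pm1$.

Map the first factor to $H\mathbb F_p$. We obtain $\bar\theta_i\in H_{d+1}(M_{i+1};\mathbb F_p)$ with $\partial\bar\theta_i=\pm1$. Since $\partial$ is $M_i$-linear, $H_*M_{i+1}$ is free over $H_*M_i$ on $1$ and $\bar\theta_i$. By induction, the square-free monomials in the $\bar\theta_i$ form a basis of $H_*M$.

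The square-free monomials in the $\theta_i$ therefore define a map from a free $M$-module to $M\otimes M$ that becomes an equivalence after applying $H\mathbb F_p\otimes_M-$. Both modules are connective and $\pi_0M=\mathbb Z/p^{e_0}$. By Nakayama's lemma the map is an equivalence. ∎

Thus $(M_*,\Gamma)=(\pi_*M,\pi_*(M\otimes M))$ is a flat Hopf algebroid, and the $\theta_i$ are primitive.

For a $G$-module $Y$, write $Y/(\xi_0,\dots,\xi_{i-1})$ for $Y\otimes_GG/\xi_0\otimes_G\cdots\otimes_GG/\xi_{i-1}$.

**Lemma 3.3.** Let $Y$ be $G$ or $\mathcal B/\tau$, and let $1\le i\le h$. Then
$$\pi_{n,s}\big(Y/(\xi_0,\dots,\xi_{i-1})\big)=0\qquad\text{for }s>n/d_i.$$

*Proof.* A $\Gamma$-comodule $K$ has a cosimplicial cobar construction, which is a module over $\pi_*M^\bullet$. Replace its part of internal degree $w$ by the $w$-fold suspended Eilenberg–Mac Lane spectrum, placed in weight $w$, and totalize. This gives a $G$-module $G(K)$ with
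$$\pi_{n,s}G(K)=\operatorname{Ext}^{s,n+s}_\Gamma(M_*,K).$$
The functor $G(-)$ is lax monoidal and takes short exact sequences to cofibre sequences. Moreover $G=G(M_*)$ and $\mathcal B/\tau=G(M_*BP)$.

Let $\Lambda_k=M_*\{1,\theta_k\}\subset\Gamma$. This is an extension of $\Sigma^{d_k+1}M_*$ by $M_*$ with class $\pm\xi_k$, so $G(\Lambda_k)\simeq G/\xi_k$. The map
$$G(\Lambda_k)\otimes_GG(K)\to G(\Lambda_k\otimes K)$$
is an equivalence, because it is one with either end of the extension in place of $\Lambda_k$. Here comodules are tensored over $M_*$.

Put $\Lambda=\Lambda_0\otimes\cdots\otimes\Lambda_{i-1}$. It now suffices to show that, for every comodule $K$ concentrated in degrees $\ge0$,
$$\operatorname{Ext}_\Gamma^{s,t}(M_*,\Lambda\otimes K)=0\qquad\text{for }t<s(d_i+1).$$

This is clear for $s=0$. By Lemma 3.2(2), multiplication is an isomorphism of comodules $\Lambda_0\otimes\cdots\otimes\Lambda_h\cong\Gamma$. Hence there is an exact sequence
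$$0\to\Lambda\otimes K\to\Gamma\otimes K\to\Lambda\otimes K'\to0,\qquad K'=\big((\Lambda_i\otimes\cdots\otimes\Lambda_h)/M_*\big)\otimes K.$$
The middle term is isomorphic to an extended comodule, so it has no higher Ext. The comodule $K'$ is concentrated in degrees $\ge d_i+1$. The claim follows by induction on $s$. ∎

## 4. Proof of Theorem B

Set
$$e=e_0,\qquad a=p^{2^he},\qquad C=a\,\langle2h+3\rangle\,e_1\cdots e_h.$$
Given $j_1,\dots,j_h$ as in the theorem, put $N_0=1$ and, for $1\le i\le h$,
$$N_i=j_i/e_i,\qquad b_i=N_0+\cdots+N_{i-1}+i+2,\qquad r_i=\langle2h+3\rangle\langle j_{i-1}\rangle.$$
The $j_i$ increase, so $b_i\le(2h+2)j_{i-1}$. Therefore
$$r_i>b_i\qquad\text{and}\qquad ar_i\mid N_i.\tag{4}$$

Let $W_1$ be the cofibre of $\hat\xi_0:\Sigma^{0,1}\mathcal S\to\mathcal S$. Its realization is $\mathbb S/p^e$. We construct inductively $\mathcal S$-module maps
$$w_i:\Sigma^{d_iN_i,N_i}W_i\to W_i,\qquad W_{i+1}=\operatorname{cofib}(w_i),$$
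with two properties:

* **(a)** The $G$-module map $w_i/\tau$ is multiplication by $\xi_i^{N_i}$.
* **(b)** The map $\operatorname{Re}w_i$ induces multiplication by $v_i^{j_i}$ on $BP$-homology.

Then $V_i=\operatorname{Re}W_i$ and $f_i=\operatorname{Re}w_i$ prove the theorem. Suppose $W=W_i$ has been constructed, and let $\iota:\mathcal S\to W$ be its bottom cell.

**Step 1: $a$ annihilates the identity of $W$.** Since $p^e=\tau\hat\xi_0$, the integer $p^e$ kills both the inclusion of the bottom cell of $W_1$ and the projection to its top cell. So $p^{2e}$ kills the identity of $W_1$. Each further cofibre at most squares the order of the identity.

**Step 2: a vanishing line.** We claim that
$$\pi_{n,s}\operatorname{End}_{\mathcal S}(W)=0=\pi_{n,s}(\mathcal B\otimes_{\mathcal S}W)\qquad\text{for }s>n/d_i+b_i.\tag{5}$$

Put $\beta=N_0+\cdots+N_{i-1}$. By (a) for the earlier maps,
$$W/\tau\simeq G/(\xi_0^{N_0},\dots,\xi_{i-1}^{N_{i-1}}).$$
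This is an iterated extension of shifts $\Sigma^{n',s'}G/(\xi_0,\dots,\xi_{i-1})$ with $n'\ge0$ and $s'\le\beta$. By Lemma 3.3, $\pi_{n,s}(W/\tau)=0$ for $s>n/d_i+\beta$.

The module $W$ is complete, being built from finitely many shifts of $\mathcal S$. The Milnor sequence for $W=\lim_rW/\tau^r$ gives $\pi_{n,s}W=0$ for $s>n/d_i+\beta+2$. The same argument applies to $\mathcal B\otimes_{\mathcal S}W$.

The cells of $W$ have bidegrees $(n',s')$ that are sums of distinct terms $(d_kN_k+1,\,N_k-1)$ with $k<i$. Since $d_k<d_i$, each cell satisfies $n'/d_i-s'\le i$. Finally, $\operatorname{End}_{\mathcal S}(W)$ is an iterated extension of the corresponding shifts $\Sigma^{-n',-s'}W$. This proves (5).

**Step 3: construction of $w_i$.** Write $d,N,r$ for $d_i,N_i,r_i$. By Step 1, the unit of $\operatorname{End}_{\mathcal S}(W)$ extends to an $\mathcal S$-module map
$$\mu:\mathcal S\otimes\mathbb S/a\to\operatorname{End}_{\mathcal S}(W).$$
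By (4), Theorem 2.1 applies to $\xi_i$, the map $\mathcal S\to\mathcal B$, and the lift $\eta_i$. It gives a class
$$z\in\pi_{dN,N}(\mathcal S/\tau^r\otimes\mathbb S/a)$$
that lifts $\xi_i^N\otimes1$ and maps to $\eta_i^N\otimes1$.

By (1), the obstruction to lifting $\mu(z)$ from $\operatorname{End}_{\mathcal S}(W)/\tau^r$ to $\operatorname{End}_{\mathcal S}(W)$ lies in bidegree $(dN-1,\,N+r+1)$. That group is zero by (4) and (5). Let $w_i$ be a lift. Modulo $\tau$ it equals $\mu(\xi_i^N\otimes1)=\xi_i^N\cdot\mathrm{id}$, which is (a).

**Step 4: the effect on $BP$-homology.** Consider the two classes $w_i\iota$ and $\eta_i^N\iota$ in $\pi_{dN,N}(\mathcal B\otimes_{\mathcal S}W)$. They agree modulo $\tau^r$, because $z$ maps to $\eta_i^N\otimes1$. By (1), their difference comes from bidegree $(dN,\,N+r)$, which is zero by (4) and (5). So they are equal.

Since $\operatorname{Re}W$ is killed by a power of $p$, we have $\operatorname{Re}(\mathcal B\otimes_{\mathcal S}W)\simeq BP\otimes\operatorname{Re}W$. Thus $\operatorname{Re}w_i$ sends the generator of the cyclic module $BP_*V_i$ to $v_i^{e_iN}=v_i^{j_i}$. This is (b). ∎

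## 5. An upper bound for the Adams–Novikov lines

Write $H^s(K)=\operatorname{Ext}^s_{BP_*BP}(BP_*,K)$. For a module $V$ graded by internal degree, put $|V|_T=\sum_{t\le T}\operatorname{rk}V_t$. On finitely generated $\mathbb Z_{(p)}$-modules, rank is subadditive in extensions and does not increase on passing to subquotients. All estimates below are for $T\ge2$.

**Proposition 5.1.** For each $s\ge0$, we have $|H^s(BP_*/p)|_T=O(T(\log T)^s)$.

*Proof.* Let $P=\mathbb F_p[t_1,t_2,\dots]$ and $Q=\mathbb F_p[q_0,q_1,\dots]$, where $|t_n|=|q_n|=2(p^n-1)$. With $t_0=1$, the coproduct and coaction are
$$t_n\mapsto\sum_it_i\otimes t_{n-i}^{p^i},\qquad q_n\mapsto\sum_iq_i\otimes t_{n-i}^{p^i}.$$
Put $\bar Q=Q/q_0$. Filtering the cobar complex by powers of $(p,v_1,v_2,\dots)$ gives the algebraic Novikov spectral sequence [Rav, §4.4]. It shows that
$$\dim H^{s,t}(BP_*/p)\le\dim H^{s,t}(P;\bar Q).$$
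So it suffices to bound $\psi_s(T)=|H^s(P;\bar Q)|_T$.

The assignment $q_n/q_0\mapsto t_n$ identifies $q_0^{-1}Q$ with the extended comodule $\mathbb F_p[q_0^{\pm1}]\otimes P$. Hence $H^0(P;Q)=\mathbb F_p[q_0]$. For $s\ge1$, it also follows that $H^{s,t}(P;Q)$ is a finitely generated $q_0$-power torsion $\mathbb F_p[q_0]$-module, so it is finite-dimensional. The kernel and cokernel of $q_0$ on it thus have the same dimension. The long exact sequence for $Q\xrightarrow{q_0}Q\to\bar Q$ then gives
$$\dim\big(H^{s,t}(P;Q)/q_0\big)\le\dim H^{s-1,t}(P;\bar Q).\tag{6}$$
For $s\ge1$, put $\varphi_s(T)=|H^s(P;Q)|_T$.

Let $P'=\mathbb F_p[t_1^p,t_2^p,\dots]$ and $D=P/(t_1^p,t_2^p,\dots)$. Then $\operatorname{Spec}D$ is the Frobenius kernel of the group scheme $\operatorname{Spec}P$, and Frobenius identifies $P$ with $P'$. We apply the Cartan–Eilenberg spectral sequence [Rav, A1.3.14]
$$H^k(P';H^l(D;K))\Longrightarrow H^{k+l}(P;K)\tag{7}$$
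to two comodules.

*The comodule $\bar Q$.* Here $D$ coacts trivially. The substitution $q_n\mapsto q_{n+1}$, $t_n\mapsto t_n^p$ identifies the $P$-comodule $Q$ with the $P'$-comodule $\bar Q$, and it does not decrease degrees. So $H^0(P';\bar Q)=\mathbb F_p[q_1]$, and $|H^k(P';\bar Q)|_T\le\varphi_k(T)$ for $k\ge1$.

The Hopf algebra $D$ is the tensor product of the Hopf algebras $\mathbb F_p[t_n]/t_n^p$, with $t_n$ primitive. Its cohomology has at most two algebra generators for each $n$. They have positive cohomological degree and internal degree at least $|t_n|$. Hence $|H^l(D;\mathbb F_p)|_T=O((\log T)^l)$.

Filter $H^l(D;\mathbb F_p)$ by internal degree, so that the quotients are trivial $P'$-comodules. Then (7) gives
$$\psi_s(T)=O\Big(T(\log T)^s+\sum_{k=1}^s(\log T)^{s-k}\varphi_k(T)\Big).\tag{8}$$

*The comodule $Q$.* The $D$-coaction is $q_n\mapsto q_n\otimes1+q_0\otimes t_n$ for $n\geq 1$. Put $\partial_n=\partial/\partial q_n$. Then $H^*(D;Q)$ is computed by the tensor product, over $\mathbb F_p[q_0]$, of the periodic complexes
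$$\mathbb F_p[q_0,q_n]\xrightarrow{q_0\partial_n}\mathbb F_p[q_0,q_n]\xrightarrow{(q_0\partial_n)^{p-1}}\mathbb F_p[q_0,q_n]\xrightarrow{q_0\partial_n}\cdots\qquad(n\ge1).$$
Only finitely many factors matter in each internal degree.

The module $\mathbb F_p[q_n]$ is free over $\mathbb F_p[\partial_n]/\partial_n^p$. So the $n$-th complex is a direct sum of $\mathbb F_p[q_0,q_n^p]$, placed in degree zero, and two-term complexes with differential $q_0$ or $q_0^{p-1}$. Multiplication by $q_0^{p-1}$ is nullhomotopic on any tensor product having such a two-term factor. Therefore
$$q_0^{p-1}H^l(D;Q)=0\quad(l>0),\qquad H^0(D;Q)=\bigoplus_{i=0}^{p-1}q_0^i\,\mathbb F_p[q_0^p,q_1^p,\dots].$$

As a comodule over $P'\cong P$, the last expression is a sum of $p$ copies of $Q$ with degrees multiplied by $p$. So the image of the edge map
$$H^s(P';H^0(D;Q))\to H^s(P;Q)$$
contributes at most $p\,\varphi_s(T/p)$ to $\varphi_s(T)$.

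The spectral sequence (7) is $\mathbb F_p[q_0]$-linear, so the cokernel of the edge map is killed by $q_0^{s(p-1)}$. By (6), this cokernel contributes at most $s(p-1)\psi_{s-1}(T)$. Thus, for $s\ge1$,
$$\varphi_s(T)\le p\,\varphi_s(T/p)+s(p-1)\,\psi_{s-1}(T).\tag{9}$$

*Induction.* By (8), $\psi_0(T)=O(T)$. Suppose that $\psi_{s-1}(T)=O(T(\log T)^{s-1})$ and that $\varphi_k(T)=O(T(\log T)^k)$ for $1\le k<s$. We have $\varphi_s(T)=0$ for $T<2$. Iterating (9) therefore bounds $\varphi_s(T)$ by $O(\log T)$ terms, each $O(T(\log T)^{s-1})$. So $\varphi_s(T)=O(T(\log T)^s)$, and (8) gives the same bound for $\psi_s(T)$. ∎

For $s\ge1$ the group $H^{s,t}(BP_*)$ is finite. Its rank is the dimension of its subgroup of elements killed by $p$, and that subgroup is a quotient of $H^{s-1,t}(BP_*/p)$. Hence
$$|H^s(BP_*)|_T=O(T(\log T)^{s-1})\qquad(s\ge1).\tag{10}$$
This is the upper bound in Theorem C.

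## 6. Counting Greek letter elements

Fix $h\ge2$. Take $e$ and $C$ from Theorem B, and put $C'=C\langle C\rangle$. Call a tuple of positive integers $j=(j_1,\dots,j_h)$ *admissible* if
$$4\mid j_1\qquad\text{and}\qquad C'\langle j_{i-1}\rangle\mid j_i\quad(2\le i\le h).$$

Recall that $v_i$ is invariant modulo $(p,v_1,\dots,v_{i-1})$. By Frobenius, for admissible $j$, the element $v_i^k$ is invariant modulo $(p,v_1^{j_1},\dots,v_{i-1}^{j_{i-1}})$ whenever $\langle j_{i-1}\rangle$ divides $k$. So the Greek letter element
$$\alpha(j)=\delta_0\delta_1\cdots\delta_{h-1}(v_h^{j_h})\in E_2^{h,t(j)},\qquad t(j)=j_h|v_h|-\sum_{i=1}^{h-1}j_i|v_i|,$$
is defined. Here $\delta_0$ is the connecting map for multiplication by $p$. For $i\ge1$, $\delta_i$ is the connecting map for multiplication by $v_i^{j_i}$ on $BP_*/(p,v_1^{j_1},\dots,v_{i-1}^{j_{i-1}})$.

**Lemma 6.1.** If $j$ is admissible, then $\alpha(j)$ is a permanent cycle.

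*Proof.* The tuple $(Cj_1,j_2,\dots,j_h)$ satisfies the hypothesis of Theorem B. For the resulting spectra, $v_h^{j_h}\in H^0(BP_*V_h)$ is a Hurewicz image, so it is a permanent cycle.

By the geometric boundary theorem [Rav, 2.3.4], the connecting map of a cofibre sequence that is short exact in $BP$-homology preserves permanent cycles. Applying this $h-1$ times gives a permanent cycle in $H^{h-1}(BP_*/p^e)$.

Now apply the reduction $\mathbb S/p^e\to\mathbb S/p$, followed by a self-map of $\mathbb S/p$ inducing $v_1^{(C-1)j_1}$. Such a self-map exists by [Ada], because $4\mid j_1$. By naturality of connecting maps, the resulting permanent cycle is $\delta_1\cdots\delta_{h-1}(v_h^{j_h})$. One more application of the geometric boundary theorem gives $\alpha(j)$. ∎

Let $\nu_T(t)$ be the number of admissible $j$ with $t(j)=t$ and $j_{h-1}\le T$.

**Lemma 6.2.** There are numbers $\epsilon_T(t)\ge0$ such that
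$$\operatorname{rk}E_\infty^{h,t}\ge\nu_T(t)-\epsilon_T(t),\qquad\sum_{1\le t\le T}\epsilon_T(t)=O\big(T(\log T)^{h-2}\big).$$
If $h=2$, one can take $\epsilon_T(t)\le3$ for all $t$.

*Proof.* Let $L=\langle T\rangle$, and consider the comodules $U_i=BP_*/(p,v_1^L,\dots,v_i^L)$. Proposition 5.1 and the exact sequences
$$0\to\Sigma^{L|v_i|}U_{i-1}\to U_{i-1}\to U_i\to0\tag{11}$$
give, by induction on $i$,
$$|H^s(U_i)|_{T'}=O\big(T'(\log T')^{s+i}\big),\tag{12}$$
with constants independent of $L$.

Let $\delta:H^0(U_{h-1})\to H^h(BP_*)$ be the composite of the connecting maps of (11), followed by $\delta_0$.

Take a tuple $j$ counted by $\nu_T(t)$. Multiplication by $\prod_{k=1}^iv_k^{L-j_k}$ defines maps
$$BP_*/(p,v_1^{j_1},\dots,v_i^{j_i})\to U_i\qquad(0\le i<h).$$
These are comodule maps, since $v_1$ is invariant modulo $p$ and $\langle j_{k-1}\rangle$ divides $L-j_k$ for $k\ge2$. They fit into maps of the defining short exact sequences. Hence the monomial
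$$y_j=v_h^{j_h}\prod_{k=1}^{h-1}v_k^{L-j_k}$$
lies in $H^0(U_{h-1})$, and $\delta(y_j)=\alpha(j)$.

The $y_j$ are distinct nonzero monomials, so they span a space of dimension $\nu_T(t)$. By Lemma 6.1, $\delta$ maps this space to permanent cycles. We may therefore let $\epsilon_T(t)$ be the sum of two terms: the dimension of $\ker\delta$ in the relevant degree, and the rank of the subgroup of $E_2^{h,t}$ consisting of eventual boundaries. For $t\le T$, all degrees that occur are $O(T)$. There are three kinds of contribution.

* For $1\le i<h$, the kernel of $H^{h-1-i}(U_i)\to H^{h-i}(U_{i-1})$ is a quotient of $H^{h-1-i}(U_{i-1})$. By (12), it contributes $O(T(\log T)^{h-2})$ in total.
* The kernel of $\delta_0$ is $H^{h-1}(BP_*)/p$. By (10), it contributes $O(T(\log T)^{h-2})$.
* The eventual boundaries are filtered by subquotients of the groups $E_2^{h-r,t-r+1}$ with $2\le r\le h$. By (10), and since $H^0(BP_*)=\mathbb Z_{(p)}$, they also contribute $O(T(\log T)^{h-2})$.

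If $h=2$, each of the three contributions is at most one in each degree, because $H^0(BP_*/p)=\mathbb F_p[v_1]$. ∎

It remains to show that $\nu_T(t)$ is usually large. Put
$$q=8(p-1),\qquad\sigma_i=\frac{p^i-1}{p-1},\qquad\Delta=C'\sigma_2\cdots\sigma_h,$$
so that $4|v_i|=q\sigma_i$. Fix a power $\lambda$ of $p$ with $\lambda\ge8\Delta$.

For an integer $u\ge1$, let $\rho_k$ be the least nonnegative residue of $-u$ modulo $\Delta\lambda^k$. Call $k\ge1$ *good for $u$* if
$$\Delta\lambda^{k-1}\le\rho_k<2\Delta\lambda^{k-1}.$$
Let $g_\ell(u)$ be the number of good $k\le\ell$.

**Lemma 6.3.**

1. The number $g_\ell(u)$ depends only on $u$ modulo $\Delta\lambda^\ell$. It is at least $\ell/(2\lambda)$ for all but a proportion $O(1/\ell)$ of these residues.
2. If $\lambda^\ell\le T$, then $\nu_T(qu)\ge\binom{g_\ell(u)}{h-1}$.

*Proof.* (1) Write $\lfloor\rho_\ell/\Delta\rfloor$ in base $\lambda$. An index $k\le\ell$ is good exactly when the coefficient of $\lambda^{k-1}$ is $1$. For a uniformly chosen residue $u$, these $\ell$ digits are independent and uniform. So $g_\ell$ is binomially distributed with mean $\ell/\lambda$. Apply Chebyshev's inequality.

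(2) Choose good indices $k_2<\cdots<k_h\le\ell$. Then $0<\rho_{k_2}<\cdots<\rho_{k_h}$. Define
$$j_1=4\rho_{k_2},\qquad j_i=\frac{4(\rho_{k_{i+1}}-\rho_{k_i})}{\sigma_i}\quad(2\le i<h),\qquad j_h=\frac{4(u+\rho_{k_h})}{\sigma_h}.$$
For $i\ge2$, the numerator of $j_i$ is divisible by $\Delta\lambda^{k_i}$, so $j_i$ is a positive multiple of $C'\lambda^{k_i}$. Also $j_{i-1}\le4\rho_{k_i}<\lambda^{k_i}$. Hence $j$ is admissible and $j_{h-1}\le T$.

The sum defining $t(j)$ telescopes to $qu$. Finally, $j$ determines the numbers $\rho_{k_i}$, and their sizes determine the $k_i$. So different choices of indices give different tuples. ∎

*Proof of Theorem C.* The upper bound is (10). For the lower bound, let $T$ be large, and take $\ell$ maximal with $\Delta\lambda^\ell\le T$. Then $\ell$ has order $\log T$.

By Lemma 6.3 there is $c>0$ such that
$$\nu_T(t)\ge2c(\log T)^{h-1}$$
for all but $O(T/\log T)$ positive multiples $t\le T$ of $q$. By Lemma 6.2, only $O(T/\log T)$ values $t\le T$ have $\epsilon_T(t)>c(\log T)^{h-1}$. For all remaining multiples of $q$, we have $\operatorname{rk}E_\infty^{h,t}\ge c(\log T)^{h-1}$. ∎

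## 7. Proofs of Theorem A and the Corollary

**Part 1.** For each $n$ there is exactly one $h\in\{B+2,\dots,B+1+q\}$ such that $q$ divides $n+h$. The group $E_\infty^{h,n+h}$ is a subquotient of $\pi_n\mathbb S_{(p)}$. Apply Theorem C to these finitely many values of $h$. It gives $c>0$ such that
$$\operatorname{rk}\pi_n\mathbb S_{(p)}\ge c(\log X)^{B+1}$$
for all but $O(X/\log X)$ integers $n\le X$. For large $X$, this exceeds $(\log X)^B$.

**Part 2.** By [BMQ, Theorem 1.2], the 2-primary tmf-Hurewicz image in degrees above 3 is generated by the classes $c_4^i\eta$ and $c_4^i\eta^2$, together with certain classes killed by powers of $2$ and $c_4$. The subgroup of all classes killed by such powers is finite in each degree and 192-periodic [BR]. So the Hurewicz image has bounded rank. The image of $J$ is cyclic in each degree.

Start with the vector space of elements of order dividing 2 in $\pi_n\mathbb S$. Pass to the kernel of the Hurewicz map, and then to a complement of its intersection with $\operatorname{im}J$. This shows that there is a constant $c_0$ with
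$$\kappa(n)\ge\operatorname{rk}\pi_n\mathbb S_{(2)}-c_0\qquad(n\ge1).\tag{13}$$
Part 2 now follows from part 1, applied with $B+1$ in place of $B$.

**Part 3.** Take $p=h=2$, so that $q=8$. Lemmas 6.2 and 6.3(2), together with (13), give
$$\kappa(8u-2)\ge g_\ell(u)-3-c_0$$
for every $u\ge1$ and every $\ell$. Choose $\ell$ so large that $\ell/(2\lambda)\ge r+3+c_0$ and that the exceptional proportion in Lemma 6.3(1) is less than $\varepsilon$. The remaining residues of $u$ modulo $\Delta\lambda^\ell$ give the required classes. ∎

**The Corollary.** For $n\ge5$, Kervaire and Milnor [KM] embed $\Theta_n/bP_{n+1}$ in $\operatorname{coker}J_n$ with index at most 2. Its $p$-rank is therefore at least $\operatorname{rk}\pi_n\mathbb S_{(p)}-2$. Apply part 1 with $B+1$ in place of $B$. ∎
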